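# An internal language theorem for type theories with higher inductive types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare categories with families with structured ∞-categories in the presence of inductive and higher inductive types. Start from Martin-Löf type theory with dependent sums and intensional identity types. Add any selection of dependent products, finite sums, natural numbers, W-types, pushouts, truncations, localisations, cumulative univalent universes and propositional resizing. We prove that the strict models and strict morphisms of the resulting theory present the ∞-category of ∞-categories with the corresponding universal structure. In particular, homotopy type theory with these higher inductive types is the internal language of the corresponding elementary ∞-toposes with a hierarchy of universes. The main tool is a strict model which serves as the graph of a functor of ∞-categories. As an application we obtain homotopy canonicity in all dimensions, also in the presence of resizing.

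## 1. Introduction

An inductive type comes with equations, such as
$$\mathsf{ind}(z,s,\mathsf{succ}\,n)\equiv s(n,\mathsf{ind}(z,s,n)).$$
A category with families has to satisfy them on the nose, and a strict morphism has to preserve the eliminator on the nose. In an ∞-category, by contrast, the natural numbers are an initial algebra. The eliminator is determined only up to a contractible choice, the equation is a homotopy, and functors preserve the structure up to equivalence. An internal language theorem says that the two descriptions nevertheless have the same content.

For extensional type theories, the comparison is made by weakening the morphisms. Coraglia and Emmenegger [2024] organise the possibilities into lax, pseudo and strict morphisms, and locate among them those needed for the biequivalence of Clairambault and Dybjer [2014]. The extensional correspondence extends, one type former at a time, up to toposes [Maietti 2005; van der Weide 2024]. For intensional theories, Kapulkin and Lumsdaine [2018] proposed to keep the strict morphisms and to invert the equivalences among them. The *internal language conjecture*, as stated by Uemura and Nguyen [2021], predicts that type theory with dependent products, univalent universes and higher inductive types is in this sense the language of elementary ∞-toposes.

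We prove this for the standard inductive and higher inductive types, together with the analogous statement for every fragment of the theory. For each theory $\mathbb T$ in Definition 3.2, localising the category of contexts gives an equivalence of ∞-categories
$$\mathrm{Mod}_{\mathbb T}[\mathcal W^{-1}]\simeq \mathrm{Cat}_{\mathbb T}.$$
On the left, point constructors compute judgementally, and universes are strictly cumulative and strictly closed under all type formers. On the right, everything is specified by universal properties. We do not treat a general schema of higher inductive types, nor inductive-inductive types.

Three cases were known, up to the presentation of the rules. Finite limits are due to Kapulkin and Szumiło [2019] and Nguyen and Uemura [2022]. Locally cartesian closed ∞-categories are treated by Nguyen and Uemura [2022], Cherradi [2025] and Petrowitsch [2026]. Petrowitsch also adds a hierarchy of univalent universes, building on [Apol and Petrowitsch 2025]. Maruyama [2026] proves a related theorem, which ours does not subsume, in which having enough universes is a property. None of these theories has natural numbers, sums or higher inductive types, and accordingly their toposes need not have colimits.

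Those proofs obtain strict structure from simplicial presheaves. The Yoneda embedding preserves limits, dependent products and univalent maps, but it does not preserve inductive types. So the strict inductive types of a presheaf model [Lumsdaine and Shulman 2020] have the wrong homotopy type. We start instead from an algebra of the right homotopy type and cover it by a *projective* one. This algebra is not strictly initial, but it has a strict eliminator wherever it has a weak one. To treat morphisms, we attach to a structure-preserving functor a strict model whose types are graphs of equivalences. A single lifting argument then gives the theorem.

Several ingredients come from earlier work. Models made of representable maps appear in [Cherradi 2022; Nguyen and Uemura 2022], and their universes come from [Shulman 2019]. Defining operations in a generic context is Voevodsky's method [Kapulkin and Lumsdaine 2021]. Adding constructors and fillers simultaneously is an idea of Lumsdaine and Shulman [2020]. Our graph model is related to the span models of [Shulman 2015; Kapulkin and Lumsdaine 2018]. Cherradi [2025] and Maruyama [2026] also rigidify functors by spans or by gluing.

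Section 2 collects the tools on simplicial presheaves and constructs projective algebras in (2.4). Section 3 defines the two sides of the equivalence and reduces it to a lifting property in (3.9). Section 4 builds the model of an ∞-category in (4.6) and the graph of a functor in (4.7), and deduces the main theorem (4.1). It ends with the consequences for strict morphisms in (4.16) and for canonicity in (4.17).

As in the work cited above, we assume enough inaccessible cardinals. *Small* refers to a Grothendieck universe in which every set belongs to a smaller Grothendieck universe.

## 2. Universes and projective algebras in simplicial presheaves

Let $\mathcal E$ be the category of simplicial presheaves on a small simplicial category, with the injective model structure. It is a presheaf topos and a proper simplicial model category whose cofibrations are the monomorphisms. Its slices present the slices of the ∞-category of presheaves. Trivial cofibrations are stable under pullback along fibrations. Hence dependent products along fibrations preserve fibrations and compute the ∞-categorical ones.

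We write $\mathrm{Sec}(A)$ for the Kan complex of sections of a fibration $A\to X$. Restriction of sections along a monomorphism is a Kan fibration, and restriction along a weak equivalence is a weak equivalence. A *point* of $X$ is a map from a representable. A subobject is *replete* if it is levelwise a union of connected components, in which case its inclusion is a fibration. A map is *$\kappa$-small* if its fibres have cardinality less than $\kappa$.

### 2.1. Universes

**Theorem 2.1** ([Shulman 2019, §§5, 6, 8]). *For every sufficiently large inaccessible $\kappa$ there is a $\kappa$-small fibration $\tilde V\to V$ in $\mathcal E$ with the following properties.*

1. *$V$ is fibrant.*
2. *If $T\to X$ is a $\kappa$-small fibration and $X'\subseteq X$, every pullback square from $T|_{X'}\to X'$ to $\tilde V\to V$ extends to one from $T\to X$.*
3. *It is univalent: the object of equivalences between two of its fibres projects to either copy of $V$ by a trivial fibration.*

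Condition (3) says that $\mathrm{Map}(X,V)$ is a union of components of the ∞-groupoid of objects over $X$ [Gepner and Kock 2017].

**Lemma 2.2.** *There are arbitrarily large inaccessibles $\kappa_0<\kappa_1<\dots<\kappa_\omega$ and corresponding universes $V_0\subseteq V_1\subseteq\dots\subseteq V_\omega$ as in (2.1), each a restriction of the later ones, such that $V_n$ is $\kappa_{n+1}$-small.*

*Let $X_0\subseteq X_1\subseteq\dots\subseteq X$, and let $T\to X$ be a $\kappa_\omega$-small fibration which is $\kappa_n$-small over $X_n$. Then $T$ is classified by a map $X\to V_\omega$ sending each $X_n$ into $V_n$.*

*Proof.* Properties (1)–(3) survive pullback along a trivial fibration. Given $V_n$, classify its fibration in a universe for some $\kappa_{n+1}>|V_n|$. Factor the classifying map as a monomorphism $V_n\to V_{n+1}$ followed by a trivial fibration. For $V_\omega$, use (2) to classify all the $V_n$ compatibly in one universe, and factor the map from their union. For the last claim, apply (2) along $X_0\subseteq X_1\subseteq\cdots$ and then along $\bigcup_n X_n\subseteq X$. ∎

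### 2.2. Projective algebras

A polynomial $Z\xleftarrow{s}E\xrightarrow{p}K\xrightarrow{t}Z$ in $\mathcal E/X$ induces an endofunctor $P=\Sigma_t\Pi_ps^*$ of $\mathcal E/Z$, which commutes with base change along maps $X'\to X$. It preserves trivial fibrations, because $p^*$ preserves monomorphisms. Algebras for $P$ and their morphisms are understood strictly in this section.

**Definition 2.3.** An algebra $c\colon PT\to T$ is *projective* if, after any base change $X'\to X$, every morphism of algebras into $T$ which is a trivial fibration has a section that is a morphism of algebras.

If $P$ is constant, the structure map of a projective algebra is monic. To see this, factor it as a monomorphism followed by a trivial fibration, and split the latter.

**Lemma 2.4.** *Every algebra $T^\circ$ receives a morphism $T\to T^\circ$ from a projective algebra which is a trivial fibration. It can be chosen so that, for every inaccessible $\kappa$ above the size of the site, $T$ is $\kappa$-small over each subobject of $X$ over which $Z$, $E$, $K$ and $T^\circ$ are $\kappa$-small.*

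*Proof.* Let $S\rightarrowtail S^+$ be the partial map classifier in the topos $\mathcal E/T^\circ$. The map $S^+\to T^\circ$ lifts against all monomorphisms. Regard $PS$ as an object over $T^\circ$ through $PT^\circ\to T^\circ$, and put $HS=S^+\sqcup PS$. This is an accessible pointed endofunctor of $\mathcal E/T^\circ$. An algebra for it is a $P$-algebra $S$ over $T^\circ$ with a retraction $S^+\to S$. Let $T$ be the initial one. Then $T\to T^\circ$ is a retract of $T^+\to T^\circ$, hence a trivial fibration.

The algebra $T$ is obtained by the transfinite construction of Kelly [1980], which uses only $H$ and colimits. Both commute with base change in $X$, so $T$ remains initial after base change. Now let $D\to T$ be a morphism of $P$-algebras and a trivial fibration. Lifting $D^+\to T^+\to T$ through it, relative to $D\rightarrowtail D^+$, gives a retraction $D^+\to D$. With this retraction $D\to T$ is a morphism of $H$-algebras, so it splits by initiality.

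To bound the fibres, we may pull back to a representable of the underlying presheaf topos. There all the data have cardinality less than $\kappa$. So $H$ preserves objects of cardinality less than $\kappa$, and it preserves $\theta$-filtered colimits for some regular $\theta<\kappa$. The construction therefore stops at stage $\theta$, with an object of cardinality less than $\kappa$. ∎

**Lemma 2.5.** *Let $(T,c)$ be projective, and let $\pi\colon(D,d)\to(T,c)$ be a morphism of algebras and a fibration. If $\pi$ has a section $e$ such that $ec$ is homotopic to $d\circ Pe$, then it has a section which is a morphism of algebras.*

*Proof.* Factor $e$ as a trivial cofibration $e'\colon T\to D'$ followed by a fibration $\rho\colon D'\to D$. Then $\pi\rho$ is a trivial fibration, and so is $P(\pi\rho)$. Its section $Pe'$ is therefore a trivial cofibration.

The map $d\circ P\rho\circ Pe'$ is homotopic to $\rho e'c$, so it lifts through $\rho$. Extending this lift along $Pe'$ gives $d'\colon PD'\to D'$ with $\rho d'=d\circ P\rho$. Thus $\rho$ and $\pi\rho$ are morphisms of algebras. Split $\pi\rho$ by projectivity and compose with $\rho$. ∎

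## 3. The two sides of the correspondence

### 3.1. Type theories and their models

We use categories with families [Dybjer 1996], or *cwfs*. They are the discrete case, with a terminal context, of the structures in [Coraglia and Emmenegger 2024]. All operations are strictly stable under substitution. For a context $\Gamma$ of a cwf $\mathbf M$, we write $\mathbf M_\Gamma$ for the contextual cwf of telescopes over $\Gamma$.

The *basic theory* has $1$ and $\Sigma$ with their $\beta$- and $\eta$-rules, and intensional identity types with judgemental computation. In the absence of $\Pi$, identity elimination is taken in Frobenius form, that is, with an extra parameter type.

**Definition 3.1.** The *inductive formers* are the following. Parameters live over a context $\Gamma$, and a map out of a coproduct stands for a list of maps.

| former | parameters | $PT$ | further requirement |
|---|---|---|---|
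| empty type | none | $\emptyset$ | none |
| sum | $A,B$ | $\Gamma.A\sqcup\Gamma.B$ | none |
| natural numbers | none | $\Gamma\sqcup\Gamma.T$ | none |
| W-type | $A$, and $B$ over $A$ | $\Gamma.A.(B\to T)$ | none |
| pushout | $A\xleftarrow{f}C\xrightarrow{g}B$ | $\Gamma.A\sqcup\Gamma.B$ | a term $\mathsf{glue}(x):\mathsf{Id}_T(c(fx),c(gx))$ |
| $k$-truncation, $k\ge-1$ | $A$ | $\Gamma.A$ | $T$ is $k$-truncated |
| localisation | $A$, and a family of maps $f$ | $\Gamma.A$ | $T$ is $f$-local |

An *algebra* is a type $T$ with *point constructors* $c\colon PT\to\Gamma.T$ over $\Gamma$, together with what the last column requires. A *displayed algebra* on $T$ is a type $D$ over $\Gamma.T$ with a map $d\colon P(\Sigma_TD)\to\Gamma.T.D$ over $c$. For pushouts it also includes a dependent path $d_{\mathsf{glue}}$ over $\mathsf{glue}$. For the last two formers it includes a witness that $\Sigma_TD$ is truncated or local.

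A cwf *supports* the former if it has the following operations.

1. For all parameters, an algebra $T$, with a witness of truncatedness or locality where relevant.
2. For each displayed algebra $D$ on $T$, a term $e$ of $D$ with $ec=d\circ Pe$ judgementally. For pushouts, also a term $\beta(x):\mathsf{Id}(\mathsf{apd}_e(\mathsf{glue}\,x),d_{\mathsf{glue}}\,x)$.

These are the computation conventions of [UFP 2013]. Locality means that precomposition with each member of $f$ is an equivalence on function types into $T$ [Rijke, Shulman and Spitters 2020]. Natural numbers and W-types are *recursive*, while for the other formers $P$ is constant.

**Definition 3.2.** A *theory* $\mathbb T$ is the basic theory together with any set of inductive formers and any of the following.

- **(Π)** Dependent products with $\beta$, $\eta$ and function extensionality.
- **(U)** Subpresheaves $\mathrm{Ty}_0\subseteq\mathrm{Ty}_1\subseteq\dots\subseteq\mathrm{Ty}$ of types of *level* $n$, closed under all the formers of $\mathbb T$. There are closed types $\mathsf U_n$ of level $n+1$ with natural bijections $\mathrm{Tm}(\Gamma,\mathsf U_n)\cong\mathrm{Ty}_n(\Gamma)$, and each $\mathsf U_n$ is univalent.
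- **(E)** Every type has a level.
- **(R)** Propositional resizing: each map $\mathsf{Prop}_n\to\mathsf{Prop}_{n+1}$ is an equivalence.

W-types, localisations and (U) presuppose (Π), while (E) and (R) presuppose (U). A *model* is a small contextual cwf supporting $\mathbb T$. Models and strict morphisms form a category $\mathrm{Mod}_{\mathbb T}$.

By an *axiom* we mean the chosen witness of function extensionality, univalence, resizing, truncatedness or locality. Each axiom is a term of a contractible type, and strict morphisms preserve it.

### 3.2. Structured ∞-categories

Let $\mathcal C$ be an ∞-category with finite limits, locally cartesian closed where needed. Parameters in $\mathcal C$ determine an ∞-category $\mathrm{Alg}(\mathcal C)$. Its objects are:

- for empty types, sums and pushouts, the cocones;
- for natural numbers, the objects with a point and an endomap;
- for W-types, the algebras of the polynomial functor;
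- for truncations and localisations, the truncated or local objects under $A$.

In each case $\mathrm{Alg}(\mathcal C)$ has finite limits, computed in $\mathcal C$.

**Definition 3.3.** An algebra in $\mathcal C/x$ is *universal* if its pullback along every $y\to x$ is initial in $\mathrm{Alg}(\mathcal C/y)$.

If $\mathcal C$ is locally cartesian closed, every initial algebra is universal, since dependent products give right adjoints to the pullback functors on algebras.

**Definition 3.4.** A *$\mathbb T$-category* is a small ∞-category with finite limits whose slices have universal algebras for all parameters of the inductive formers in $\mathbb T$. The other clauses of $\mathbb T$ are read as follows.

- **(Π)** It is locally cartesian closed.
- **(U)** It is equipped with classes of maps $\mathcal S_0\subseteq\mathcal S_1\subseteq\cdots$. The class $\mathcal S_n$ consists of the pullbacks of a univalent map $\tilde u_n\to u_n$, with $u_n\to1$ in $\mathcal S_{n+1}$. It contains the equivalences and is closed under composition, diagonals, dependent products and the inductive formers of $\mathbb T$.
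- **(E)** Every map lies in some $\mathcal S_n$.
- **(R)** Every monomorphism in some $\mathcal S_n$ lies in $\mathcal S_0$.

A functor is *logical* if it preserves finite limits and, when they belong to $\mathbb T$, universal algebras, dependent products and the maps $\tilde u_n\to u_n$, all up to equivalence. This defines an ∞-category $\mathrm{Cat}_{\mathbb T}$, whose mapping spaces consist of logical functors and natural equivalences.

### 3.3. The localisation functor

For a model $\mathbf M$, let $L\mathbf M$ be the ∞-categorical localisation of its category of contexts at the homotopy equivalences.

**Remark 3.5.** Contexts form a fibration category in which trivial fibrations have sections [Avigad, Kapulkin and Lumsdaine 2015]. We use the following standard consequences.

1. $L\mathbf M$ has finite limits, $\mathbf M\to L\mathbf M$ preserves the terminal object and pullbacks of display maps, and $L(\mathbf M_\Gamma)\simeq L\mathbf M/\Gamma$. A functor on $\mathbf M$ which inverts equivalences and preserves these limits induces a left exact functor on $L\mathbf M$ [Cisinski 2019, §§7.5–7.6].
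2. Every object over $\Gamma$ is equivalent to a display map $\Gamma.A\to\Gamma$. The components of its space of sections are the terms of $A$ modulo $\mathsf{Id}$, and $\mathsf{Id}_A$ presents its diagonal.
3. $\Pi$-types present dependent products [Kapulkin 2017]. A family satisfies the univalence axiom exactly when its image is a univalent map [Apol and Petrowitsch 2025].
4. A left exact functor between ∞-categories with finite limits is an equivalence if it is conservative and essentially surjective on all slices [Cisinski 2019, §7.6]. For a functor out of $L\mathbf M$, conservativity can be tested on display maps.
5. Apply (2) to one entry at a time. It shows that parameters, algebras and morphisms into an algebra $T$ in $L\mathbf M/\Gamma$ come, up to equivalence, from parameters, algebras and displayed algebras in $\mathbf M$. A section of $\Sigma_TD\to T$ in $\mathrm{Alg}$ consists of a section $e$ of $D$, a path from $ec$ to $d\circ Pe$ and, for pushouts, a compatible path from $\mathsf{apd}_e(\mathsf{glue})$ to $d_{\mathsf{glue}}$. Here path induction identifies paths in $\Sigma_TD$ over $p$ with dependent paths, and identifies the image of $p$ under $e$ with $\mathsf{apd}_e(p)$.

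**Proposition 3.6.** *Localisation defines a functor $L\colon\mathrm{Mod}_{\mathbb T}\to\mathrm{Cat}_{\mathbb T}$.*

*Proof.* Let $T$ be an inductive type over $\Gamma$. By (3.5.5), its eliminator splits every morphism into $T$ in $\mathrm{Alg}(L\mathbf M/\Gamma)$. In an ∞-category with finite limits, such an object is initial. Indeed, $\mathrm{Map}(T,S)$ is inhabited because $T\times S\to T$ splits, and it is connected because equalisers split. Applying this to the cotensors of $S$ by spheres shows that it is contractible. Stability under substitution then makes $T$ universal.

Let $\mathcal S_n$ consist of the maps equivalent to display maps of level $n$. The remaining conditions follow from (3.5.1–3). A strict morphism preserves the types that present all this structure, so it induces a logical functor. ∎

Let $\mathcal W$ be the class of morphisms inverted by $L$. These are the type-theoretic equivalences of [Kapulkin and Lumsdaine 2018].

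### 3.4. Fibrations of models

**Definition 3.7.** A morphism $f\colon\mathbf M\to\mathbf N$ is a *fibration* if the following hold for every type $A$ over a context $\Gamma$ of $\mathbf M$.

- **(F1)** Every equivalence $B\to fA$ over $f\Gamma$ is the image of an equivalence $\bar B\to A$ over $\Gamma$.
- **(F2)** For every term $a$ of $A$, every path $p:\mathsf{Id}(fa,b)$ is the image of a path $\bar p:\mathsf{Id}(a,\bar b)$.

It is a *trivial fibration* if it is surjective on the types over each context and on the terms of each type. A model is *cofibrant* if morphisms out of it lift through trivial fibrations.

Models are essentially algebraic structures; under (E), one sorts them by level. Trivial fibrations are defined by lifting against a set of maps; under (E), lifting terms suffices, since types are terms of universes. So $\mathrm{Mod}_{\mathbb T}$ has limits, an initial object and a functorial cofibrant replacement.

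**Lemma 3.8.**

1. *Fibrations are closed under composition and pullback, and include all maps to the terminal model.*
2. *$L$ preserves the terminal object and pullbacks along fibrations.*
3. *The trivial fibrations are the fibrations in $\mathcal W$.*

*Proof.* Only the claims about pullbacks need an argument in (1) and (2). Let $f\colon\mathbf M\to\mathbf N$ be a fibration, and let $\mathbf M''$ be its pullback along $g\colon\mathbf M'\to\mathbf N$.

Suppose that both components of a type $(A,A')$ of $\mathbf M''$ are contractible. Choose terms $a$ and $a'$ and a path from $fa$ to $ga'$. By (F2) we can replace $a$ by a term over $ga'$, so $(A,A')$ has a term. The same applies to its identity type in the context of two variables, so $(A,A')$ is contractible. Hence the projections jointly reflect equivalences. Conditions (F1) and (F2) for $\mathbf M''\to\mathbf M'$ now follow from those for $f$.

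The left exact functor $L\mathbf M''\to L\mathbf M\times_{L\mathbf N}L\mathbf M'$ is thus conservative. An object in a slice of its target is given by types $A$, $A'$ and an equivalence $gA'\to fA$, and it is in the essential image by (F1). So the functor is an equivalence, by (3.5.4).

This is also a pullback in $\mathrm{Cat}_{\mathbb T}$, because a functor into $L\mathbf M''$ with logical components is logical. For limits, dependent products and universal algebras, this follows from joint conservativity. For universes, use in addition that the space of pullback squares from a given map to a univalent map is empty or contractible.

For (3), a trivial fibration reflects contractibility. So it is a fibration, and it lies in $\mathcal W$ by (3.5.4). Conversely, a map in $\mathcal W$ is surjective on types and terms up to equivalences and paths, which (F1) and (F2) remove. ∎

**Proposition 3.9.** *Suppose that every logical functor $\mathcal D\to L\mathbf Z$ is equivalent, over $L\mathbf Z$, to the image of a fibration into $\mathbf Z$. Then $L$ induces an equivalence $\mathrm{Mod}_{\mathbb T}[\mathcal W^{-1}]\simeq\mathrm{Cat}_{\mathbb T}$.*

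*Proof.* Taking $\mathbf Z$ terminal gives essential surjectivity. For full faithfulness we first prove the following.

$(*)$ *Let $\mathbf X$ be cofibrant, $g\colon\mathbf X\to\mathbf Z$ a morphism and $q\colon\mathbf E\to\mathbf Z$ a fibration. Every lift of $Lg$ through $Lq$ is homotopic, as a lift, to the image of a strict lift.*

By (3.8.2) we may pull back and assume that $g$ is an identity. Present the given section $L\mathbf X\to L\mathbf E$ by a fibration $\mathbf E'\to\mathbf E$. The composite $\mathbf E'\to\mathbf X$ is a fibration in $\mathcal W$, so it has a section. The resulting map $\mathbf X\to\mathbf E'\to\mathbf E$ is the required lift.

Now fix a cofibrant $\mathbf N$ and put $\mathcal C=L\mathbf N$. We construct a Reedy fibrant semisimplicial object $\mathbf N_\bullet$ of cofibrant models, with $\mathbf N_0=\mathbf N$, and an equivalence from the constant diagram $\mathcal C$ to $L\mathbf N_\bullet$. Suppose this is done below degree $n$. The matching object $M_n\mathbf N$ is built by finitely many pullbacks along fibrations, so $L$ preserves it. The equivalence constructed so far gives a map $\mathcal C\to LM_n\mathbf N$. Present it by a fibration $\mathbf N_n\to M_n\mathbf N$ with cofibrant domain.

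For cofibrant $\mathbf X$, consider the map of semisimplicial spaces
$$\mathrm{Hom}(\mathbf X,\mathbf N_\bullet)\to\mathrm{Map}(L\mathbf X,L\mathbf N_\bullet)\simeq\mathrm{Map}(L\mathbf X,\mathcal C).$$
By $(*)$, the matching maps of each of its fibres are surjective on components. In a Reedy fibrant replacement of a fibre they are Kan fibrations, hence surjective in every simplicial degree. A semisimplicial set in which all boundaries can be filled is contractible. So every fibre has contractible colimit, and we obtain an equivalence
$$\operatorname{colim}_n\mathrm{Hom}(-,\mathbf N_n)\simeq\mathrm{Map}(L-,\mathcal C)\tag{1}$$
of presheaves on cofibrant models.

Let $\ell$ be the localisation of the category of cofibrant models at $\mathcal W$. Its target is $\mathrm{Mod}_{\mathbb T}[\mathcal W^{-1}]$, by functorial cofibrant replacement. Apply left Kan extension along $\ell$ to (1). The right-hand side is unchanged, since it inverts $\mathcal W$. The left-hand side becomes $\mathrm{Map}(-,\ell\mathbf N)$, since all face maps lie in $\mathcal W$ and the indexing category is weakly contractible. This is full faithfulness. ∎

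## 4. The equivalence between models and $\mathbb T$-categories

We can now state the main result.

**Theorem 4.1.** *For every theory $\mathbb T$ as in Definition 3.2, the functor $L$ induces an equivalence of ∞-categories*
$$\mathrm{Mod}_{\mathbb T}[\mathcal W^{-1}]\simeq\mathrm{Cat}_{\mathbb T}.$$

**Remark 4.2.** Let $\mathsf{HoTT}$ be the theory with (Π), (U), (E), empty types, sums, natural numbers, W-types, pushouts and truncations. With (R) added, its $\mathbb T$-categories are elementary ∞-toposes in the sense of Shulman [2017] and Rasekh [2018], including finite colimits and a subobject classifier. They come equipped with an exhaustive sequence of universes, closed under the formers, of which the first contains all monomorphisms.

The theorem also applies without universes, for instance to locally cartesian closed ∞-categories with finite colimits and W-types. It applies without dependent products too, for instance to ∞-categories with finite limits, universal finite colimits and a parametrised natural numbers object.

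We verify the hypothesis of (3.9), first on objects and then on functors. Clause (E) is ignored until the end of each construction.

### 4.1. The model of a $\mathbb T$-category

Fix a $\mathbb T$-category $\mathcal C$. Let $\mathcal Q$ be the category of simplicial presheaves on a simplicial category presenting $\mathcal C$. A map into $X$ is *representable* if its homotopy pullback along every point of $X$ is equivalent to an object of $\mathcal C$. By descent [Lurie 2009, §6.1.3], such maps form the ∞-category
$$\mathrm{Rep}(X)\simeq\lim_{c\to X}\mathcal C/c.$$
It is closed under finite limits in the slice over $X$, and under dependent products if $\mathcal C$ has them.

The transition functors in this limit preserve universal algebras. So all parameters in $\mathrm{Rep}(X)$ have an initial algebra, characterised by being universal at every point. We call it *universal* too.

The presheaf $c\mapsto(\mathcal C/c)^{\simeq}$ is small and classifies representable maps. We can therefore choose universes $V_n$ as in (2.2) so that every representable map is equivalent to a $\kappa_0$-small fibration. Let $V^{\mathcal C}\subseteq V_\omega$ be the replete subobject over which the universal fibration is representable. Let $U_n\subseteq V_n$ be the replete subobject over which it is pointwise in $\mathcal S_n$.

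Define a cwf $\mathbf Y^+$ whose contexts are the objects of $\mathcal Q$. Its types over $X$ are the maps $X\to V^{\mathcal C}$, and its terms are sections. A type has level $n$ if it factors through $U_n$.

The premises of any rule are represented by a *generic context* $X$, built from $V^{\mathcal C}$ using dependent products and finite limits. A substitution-stable operation amounts to one instance of the conclusion over $X$. For a formation rule, the premises of level $n$ are represented by a subobject $X_n\subseteq X$.

**Lemma 4.3.** *The cwf $\mathbf Y^+$ supports the part of $\mathbb T$ without inductive formers, and $L(\mathbf Y^+_X)\simeq\mathrm{Rep}(X)$ for all $X$.*

*Proof.* Interpret $1$, $\Sigma$, $\Pi$ and $\mathsf{Id}$ in the generic context by identities, composites, dependent products and fibrewise cotensors with $\Delta^1$. These preserve representability, the classes $\mathcal S_n$ and $\kappa_n$-smallness. So (2.2) classifies them compatibly with levels.

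Reflexivity and its pullbacks along display maps are trivial cofibrations, which gives identity elimination. Function extensionality holds because dependent products commute with cotensors.

The functor $L(\mathbf Y^+_X)\to\mathrm{Rep}(X)$ is left exact and essentially surjective on slices. It is conservative because trivial fibrations have sections. So it is an equivalence by (3.5.4).

The object $U_n$ is fibrant and $\kappa_{n+1}$-small. By univalence of $V_n$ and the choice of $\kappa_0$, its value at $c$ is the ∞-groupoid of maps into $c$ lying in $\mathcal S_n$. Hence $U_n\simeq u_n$, and we can classify $U_n$ by a closed type of level $n+1$. Univalence and resizing hold by (3.5), since they hold in $\mathcal C$. ∎

For a displayed algebra $D$ over $X$, define a simplicial set $\mathrm{Elim}(D)$. Its $k$-simplices are the following data over $X\times\Delta^k$.

- For a non-recursive former, a term $e$ of $D$ with $ec=d$, together with a term $\beta$ as in (3.1) in the case of pushouts.
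- For a recursive former, a term $e$ of $D$ together with a fibrewise simplicial homotopy $h$ from $ec$ to $d\circ Pe$.

**Lemma 4.4.** *Let $T$ be a universal algebra in $\mathbf Y^+$, with $c$ monic if the former is not recursive. Then $\mathrm{Elim}(D)$ is a contractible Kan complex for every displayed algebra $D$ on $T$.*

*Proof.* In the recursive case, $\mathrm{Elim}(D)$ is the homotopy equaliser of $e\mapsto ec$ and $e\mapsto d\circ Pe$. Otherwise restriction along $c$ is a Kan fibration, so the terms extending $d$ form its homotopy fibre. Since identity types are path objects, adding $\beta$ takes the further homotopy fibre of $e\mapsto\mathsf{apd}_e(\mathsf{glue})$ over $d_{\mathsf{glue}}$. In all cases we obtain the space of sections of $\Sigma_TD\to T$ in $\mathrm{Alg}(\mathrm{Rep}(X))$, which is contractible by initiality. ∎

It is convenient to regard identity types as algebras as well. Such an algebra is a type $T$ over $X.A.A$ with a map $c\colon X.A\to X.A.A.T$ over the diagonal. It is universal if $c$ is a weak equivalence.

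**Lemma 4.5.** *Any two universal algebras in $\mathbf Y^+$ with the same parameters over $X$ are the two ends of an algebra over $X\times\Delta^1$ with constant parameters.*

*Proof.* The constructors of an algebra amount to one map $QT\to T$ over the base of $T$. Here $QT$ is the double mapping cylinder for pushouts, $X.A$ for identity types, and $PT$ otherwise.

Given universal algebras $(T',c')$ and $(T'',c'')$, there is a weak equivalence $w\colon T'\to T''$ with $wc'$ homotopic to $c''\circ Qw$ over the base. By (2.1.3), there is a type $\bar T$ over the cylinder on the base with ends $T'$ and $T''$. It comes with a weak equivalence $\bar w\colon\bar T\to T''\times\Delta^1$ with ends $w$ and $\mathrm{id}$.

We must extend $(c',c'')$ from the ends of $Q\bar T$ to all of it. After composing with $\bar w$, the map $(c''\times\Delta^1)\circ Q\bar w$ is such an extension up to homotopy. Since $\bar w$ is a weak equivalence of fibrations and the inclusion of the ends is monic, a strict extension exists. ∎

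**Proposition 4.6.** *The cwf $\mathbf Y^+$ supports the inductive formers of $\mathbb T$, and its inductive types are universal and projective. There is a model $\mathbf Y(\mathcal C)$ of $\mathbb T$ with $L\mathbf Y(\mathcal C)\simeq\mathcal C$.*

*Proof.* Let $X$ be the generic context of parameters. Present the universal algebra by an algebra $T^\circ$ whose carrier is a $\kappa_0$-small fibration. Apply (2.4) to its point constructors, obtaining $q\colon T\to T^\circ$. The path constructor, if there is one, lifts through the trivial fibration $q$. So $T$ is a universal algebra. Over $X_n$ it is $\kappa_n$-small and pointwise in $\mathcal S_n$, so (2.2) classifies it compatibly with levels. The axiom of truncatedness or locality is inhabited by (3.5).

In the generic context for elimination, choose a vertex of $\mathrm{Elim}(D)$ by (4.4). For a non-recursive former, this is the required eliminator. For a recursive former, (2.5) turns it into one.

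Let $\mathbf Y(\mathcal C)=\mathbf Y^+_1$. Under (E), keep only the types that have a level. The proof of (4.3) gives $L\mathbf Y(\mathcal C)\simeq\mathcal C$ in either case, compatibly with the universes. ∎

### 4.2. The graph of a logical functor

The next statement is proved over this subsection and the following one.

**Proposition 4.7.** *Let $\mathbf M$ be a model and $F\colon L\mathbf M\to\mathcal C$ a logical functor. There is a fibration of models*
$$(\pi_0,\pi_1)\colon\mathbf G(F)\to\mathbf M\times\mathbf Y(\mathcal C)$$
*such that $\pi_0$ is a trivial fibration and $L\pi_1\simeq F\circ L\pi_0$.*

Let $\mathcal P$ be the category of simplicial presheaves on the ordinary category of contexts of $\mathbf M$, with Yoneda embedding $y$. The map $\mathrm{Tm}\to\mathrm{Ty}$ of $\mathbf M$ is a fibration in $\mathcal P$, as is any map between discrete objects. It defines a cwf $\mathbf M^+$ on $\mathcal P$ whose types over $X$ are the maps $X\to\mathrm{Ty}$, as in [Awodey 2018]. All operations of $\mathbf M$ extend elementwise, and $\mathbf M^+_1\cong\mathbf M$. By the $\eta$-rules, its $\Sigma$- and $\Pi$-types are composites and dependent products in $\mathcal P$. Note that its type-theoretic equivalences need not be weak equivalences of $\mathcal P$.

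Rectify $\mathbf M\to L\mathbf M\to\mathcal C$ to a functor $f\colon\mathbf M\to\mathcal Q$ [Lurie 2009, 4.2.4.4]. For $X\in\mathcal P$, let $\Lambda X$ be the diagonal of the bar construction
$$[k]\mapsto\coprod_{\Gamma_0\to\dots\to\Gamma_k}f(\Gamma_0)\times X(\Gamma_k).$$
The functor $\Lambda$ preserves colimits, simplicial tensors, monomorphisms and weak equivalences, and $\Lambda y\Gamma\simeq F\Gamma$ naturally. So it is part of a simplicial Quillen adjunction $\Lambda\colon\mathcal P\rightleftarrows\mathcal Q:\Phi$, and it presents the colimit-preserving extension of $\mathbf M\to\mathcal C$ to presheaves.

**Lemma 4.8.** *The functor $\Lambda$ induces left exact functors $L(\mathbf M^+_X)\to\mathrm{Rep}(\Lambda X)$ which commute with change of $X$. They preserve dependent products, send inductive types to universal algebras, and send types of level $n$ to maps that are pointwise in $\mathcal S_n$.*

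*Proof.* Write $X$ as the homotopy colimit of its points $y\Gamma\to X$. For a type $A$ over $X$, the map $\Lambda(X.A)\to\Lambda X$ is then the colimit of the maps $F(\Gamma.A)\to F\Gamma$. These form a cartesian transformation, because $F$ is left exact. By descent, each of them is a pullback of the colimit.

Every point of $\Lambda X$ factors up to homotopy through some $F\Gamma$. So all the assertions can be checked after pullback to the objects $F\Gamma$, where they hold because $F$ is logical. ∎

Choose universes $V'_n$ in $\mathcal P$ as in (2.2), with cardinals $\kappa'_n$. Take $\kappa'_0$ larger than the sizes of $\mathbf M$ and of $\Phi\tilde V_\omega$.

Let $\mathcal G$ be the category of triples $\Theta=(\Theta_0,\Theta_1,\Theta_r)$ with $\Theta_0,\Theta_r\in\mathcal P$ and $\Theta_1\in\mathcal Q$, equipped with a map $\Theta_r\to\Theta_0\times\Phi\Theta_1$. It is an Artin gluing, so it is a topos and its projection to $\mathcal P\times\mathcal Q$ preserves dependent products. Products with simplicial sets are taken componentwise.

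Call $\Theta$ *balanced* if $\Theta_r\to\Theta_0$ and $\Lambda\Theta_r\to\Theta_1$ are weak equivalences. The terminal object is balanced, and so are coproducts of balanced objects. The functor $\Theta\mapsto\Theta_r$ has a left adjoint $R\mapsto R^\natural=(R,\Lambda R,R)$, whose values are balanced.

**Definition 4.9.** Let $A_0$ be a type of $\mathbf M^+$ over $\Theta_0$, and $A_1$ a type of $\mathbf Y^+$ over $\Theta_1$. Write $\Theta_r[A]$ for the pullback of $\Theta_0.A_0\times\Phi(\Theta_1.A_1)$ to $\Theta_r$. Given $A_r\colon\Theta_r[A]\to V'_\omega$, put
$$\Theta.A=(\Theta_0.A_0,\ \Theta_1.A_1,\ \Theta_r[A].A_r).$$
The triple $A=(A_0,A_1,A_r)$ is a *graph type* if

- **(G1)** the map $(\Theta.A)_r\to\Theta_r.A_0$ is a weak equivalence, and
- **(G2)** the map $\Lambda(\Theta.A)_r\to(\Lambda\Theta_r).A_1$ is a weak equivalence.

It has level $n$ if $A_0$ and $A_1$ do and $A_r$ factors through $V'_n$. Its terms are the sections of $\Theta.A\to\Theta$.

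If $\Theta$ is balanced, then so is its extension by a graph type. By the first part of the next lemma, graph types form a cwf $\mathbf G^+$ on $\mathcal G$, with strict projections to $\mathbf M^+$ and $\mathbf Y^+$.

**Lemma 4.10.**

1. *Being a graph type is stable under substitution and can be tested on the points of $\Theta_r$. The points where it holds determine a replete subobject.*
2. *If $\Theta$ is balanced, every type $A_0$ over $\Theta_0$ lifts to a graph type with $A_r$ in $V'_0$. The lift has level $n$ if $A_0$ does.*
3. *If $\Theta=R^\natural$ and $A_0$ has level $n$, the space of its lifts of level $n$ is contractible.*

*Proof.* The projection $p\colon\Theta_r[A]\to\Theta_r.A_0$ is a $\kappa'_0$-small fibration. In the ∞-category of presheaves, an object over $\Theta_r[A]$ whose composite with $p$ is invertible is the same as a section of $p$. By adjunction, this is a map
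$$\varphi\colon\Lambda(\Theta_r.A_0)\to(\Lambda\Theta_r).A_1$$
over $\Lambda\Theta_r$. Condition (G2) says that $\varphi$ is an equivalence. The fibrewise mapping path fibration of a section of $p$ is $\kappa'_0$-small. So, by univalence of $V'_n$, the space of maps $A_r$ into $V'_n$ satisfying (G1) and (G2) is the space of equivalences $\varphi$, naturally in $A_1$.

For (1), condition (G1) concerns a map of fibrations over $\Theta_r$, so it is stable and can be tested on points. The same holds for (G2), since $\varphi$ commutes with base change by (4.8) and the points of $\Theta_r$ cover $\Lambda\Theta_r$. Both tests depend only on the homotopy class of the point.

For (2), transport $\Lambda(\Theta_r.A_0)$ along the equivalence $\Lambda\Theta_r\to\Theta_1$ and present it by a type $A_1$ classified in $V_0$.

For (3), the space in question consists of the maps $A_1\colon\Lambda R\to U_n$ together with an equivalence from $\Lambda(R.A_0)$. It is contractible because $U_n$ classifies $\mathcal S_n$. ∎

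Terms of a type $D$ over the contexts $\Theta\times\Delta^k$ form a simplicial set $\mathrm{Sec}(D)$. Given $c\colon\Xi\to\Theta$ and a term $d$ of $c^*D$, let $\mathrm{Sec}(D;d)$ consist of the terms that restrict to $d$.

**Lemma 4.11.** *Let $c\colon\Xi\to\Theta$ be a map of balanced objects with $c_1$ and $c_r$ monic. Let $D$ be a graph type over $\Theta$ and $d$ a term of $c^*D$. Then*
$$\mathrm{Sec}(D;d)\to\mathrm{Sec}(D_0;d_0)\times\mathrm{Sec}(D_1;d_1)$$
*is a Kan fibration, and its first component is a trivial fibration. In particular, the displayed map is surjective if $\mathrm{Sec}(D_1;d_1)$ is contractible.*

*Proof.* The first claim is the lifting property of the fibration classified by $D_r$ against the pushout-products of $c_r$ with horn inclusions.

For the second, suppose first that $\Xi=\emptyset$. Sections of $(\Theta.D)_r\to\Theta_r$ map by a Kan fibration to
$$\mathrm{Sec}(D_0|_{\Theta_r})\times\mathrm{Sec}(D_1|_{\Lambda\Theta_r}).$$
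The complex $\mathrm{Sec}(D)$ is the pullback of this fibration along restriction from $\mathrm{Sec}(D_0)\times\mathrm{Sec}(D_1)$. That restriction is a weak equivalence, since $\Theta$ is balanced. Together with (G1), this shows that the Kan fibration $\mathrm{Sec}(D)\to\mathrm{Sec}(D_0)$ is a weak equivalence.

In general, consider
$$\mathrm{Sec}(D)\to\mathrm{Sec}(c^*D)\times_{\mathrm{Sec}(c_0^*D_0)}\mathrm{Sec}(D_0).$$
It is a Kan fibration, as one sees by extending the component in $\mathbf Y^+$ and then the third component. It is a weak equivalence by the case just treated. Now take the fibre over $d$. ∎

### 4.3. Type formers in the graph

By (4.10.1), graph types are represented by an object $\mathcal V=(\mathrm{Ty},V^{\mathcal C},\mathcal V_r)$ of $\mathcal G$. Here $\mathcal V_r$ is a replete subobject of the object, over $\mathrm{Ty}\times\Phi V^{\mathcal C}$, of maps from the fibre of $\mathrm{Tm}\times\Phi\tilde V_\omega$ to $V'_\omega$. Those of level $n$ are represented by a subobject $\mathcal V_n=(\mathrm{Ty}_n,U_n,\mathcal V_{n,r})$. So every rule has a generic context $\Theta$ in $\mathcal G$.

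We want both projections to preserve all operations strictly. This prescribes the first two components of the conclusion of each rule. The third component, and the conditions on it, are unchanged by substitution along $(\Theta_r)^\natural\to\Theta$. *We may therefore assume that the generic context is balanced.* For formation rules we always classify the third component using (2.2), with the filtration of $\Theta_r$ by levels.

**Lemma 4.12.** *The cwf $\mathbf G^+$ supports $1$ and $\Sigma$ and, if they belong to $\mathbb T$, the $\Pi$-types and the universe types. The projections preserve them strictly.*

*Proof.* For $1$ and $\Sigma$ take identities and composites in $\mathcal G$. For $\Pi$ take the dependent product in $\mathcal G$. Its third component is the fibration
$$\Pi(A,B)_r(f_0,f_1)=\prod_{a_0,\,a_1,\,a_r}B_r(f_0a_0,f_1a_1),$$
which is $\kappa'_n$-small when $A$ and $B$ have level $n$.

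To check (G1) on the fibre over a point $y\Gamma\to\Theta_r$, substitute to $(y\Gamma)^\natural$. The map on fibres becomes $\mathrm{Sec}(B)\to\mathrm{Sec}(B_0)$, over the balanced context $(y\Gamma)^\natural.A$. It is a weak equivalence by (4.11).

For (G2), consider the evaluation map in $\mathcal G$. By (G1) and (4.8), it exhibits $\Lambda(\Theta.\Pi(A,B))_r$ as the dependent product of
$$\Lambda(\Theta.A.B)_r\to\Lambda(\Theta.A)_r\to\Lambda\Theta_r.$$
This diagram maps by weak equivalences to $\Theta_1.A_1.B_1\to\Theta_1.A_1\to\Theta_1$. The map to $\Theta_1.\Pi(A_1,B_1)$ commutes with evaluation, so it is a weak equivalence too.

For universes, the map $\mathcal V_{n,r}\to\mathrm{Ty}_n\times\Phi U_n$ is a $\kappa'_{n+1}$-small fibration, because $V'_n$ is fibrant and replete inclusions are fibrations. Since $\mathrm{Ty}_n\cong y\mathsf U_n$, it defines a triple over the terminal context, with extension $\mathcal V_n$. Condition (G1) is (4.10.3) for $R=y\Gamma$.

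For (G2), the generic graph type shows that $\Lambda\mathcal V_{n,r}\to U_n$ classifies the image under $\Lambda$ of the generic type of level $n$ of $\mathbf M$. This image is $F(\tilde u_n\to u_n)$, which is itself a classifier for $\mathcal S_n$. So the map is an equivalence. We have obtained a closed graph type of level $n+1$ whose terms are exactly the graph types of level $n$. ∎

The next lemma applies first to identity types and then, once these are available, to the inductive formers.

**Lemma 4.13.** *Let parameters be given over a balanced $\Theta$, and let $T_0$ and $T_1$ be the algebras chosen for their components in $\mathbf M^+$ and $\mathbf Y^+$. There is a graph type $T^\circ$, with constructors, which projects to $T_0$ and $T_1$ and whose third component is classified in $V'_0$.*

*Proof.* Lift the carrier of $T_0$ by (4.10.2) and its constructors by (4.11). Let $T'_1$ be the resulting algebra in $\mathbf Y^+$. For balanced $\Xi$ there are natural weak equivalences
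$$\Lambda\Xi_0\leftarrow\Lambda\Xi_r\to\Xi_1.\tag{2}$$
They identify $T'_1$, with its constructors, with the image of $T_0$ under $\Lambda$. So $T_1'$ is universal by (4.8). By (4.5) there is an algebra over $\Theta_1\times\Delta^1$ from $T'_1$ to $T_1$.

We extend our lift over $\Theta\times\Delta^1$, using this algebra as second component and keeping $T_0$ constant. The third component of each entry is a map out of a fibration over $\Theta_r\times\Delta^1$. It is already given over $\Theta_r\times\{0\}$, so it must be extended along a trivial cofibration. The carrier extends because $V'_0$ is fibrant, and it remains a graph type by (4.10.1). Each constructor then extends by lifting against the fibration classified by the third component of its type. Let $T^\circ$ be the restriction to the other end. ∎

**Lemma 4.14.** *The cwf $\mathbf G^+$ supports identity types and the axioms in (Π), (U) and (R), and the projections preserve them strictly. For balanced $\Theta$, the morphism $\mathbf G^+_\Theta\to\mathbf M^+_{\Theta_0}\times\mathbf Y^+_{\Theta_1}$ satisfies (F1) and (F2), and its first component is a trivial fibration.*

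*Proof.* Formation and reflexivity are given by (4.13). For elimination, apply (4.11) to the reflexivity map, or to its pullback in the Frobenius case. This map is monic and its second component is a trivial cofibration, so $\mathrm{Sec}(D_1;d_1)$ is contractible. The eliminators of $\mathbf M^+$ and $\mathbf Y^+$ therefore have a common lift satisfying the computation rule.

By (4.11) again, if $D_1$ is contractible then any terms of $D_0$ and $D_1$ have a common lift to $D$. This provides the axioms. Applied to $\Sigma_{x:A}\mathsf{Id}(a,x)$, it gives (F2). The first component is a trivial fibration by (4.10.2) and (4.11), so it reflects equivalences.

For (F1), let $w_i\colon B_i\to A_i$ be equivalences for $i=0,1$, and let $B_r$ be the restriction of $A_r$ along them. Restricting along $w_1$ preserves (G1), because $\Phi$ preserves weak equivalences between fibrations. Restricting along $w_0$ then pulls back a trivial fibration. Condition (G2) follows by two-out-of-three, since $\Lambda w_0$ and $w_1$ are weak equivalences. The resulting map $B\to A$ is an equivalence because $w_0$ is. ∎

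**Lemma 4.15.** *The cwf $\mathbf G^+$ supports the inductive formers of $\mathbb T$, and the projections preserve them strictly.*

*Proof.* *Formation and introduction.* Work in the generic context of parameters. Take $T^\circ$ from (4.13) and put $Z=\Theta_r[T^\circ]$.

For an object $S$ over $Z$, point constructors on $(T_0,T_1,S)$ lying over $c_0$ and $c_1$ amount to an algebra structure for a polynomial endofunctor $P_r$ of $\mathcal P/Z$, defined over $\Theta_r$. It is constant for the non-recursive formers. For natural numbers it is $\Theta_r\sqcup S$, mapped to $Z$ by zero and successor. For W-types, a shape is a triple $(a,f_0,f_1)$, where $a\in(\Theta.A)_r$ and $f_i$ is an element of the function type $B_i(a_i)\to T_i$. This shape lies over $(c_0(a_0,f_0),c_1(a_1,f_1))$. Its positions are the elements $b\in(\Theta.A.B)_r$ over $a$, and $b$ lies over $(f_0b_0,f_1b_1)$.

These data are $\kappa'_n$-small where the parameters have level $n$. Apply (2.4) to the third component of $T^\circ$, and classify the result by (2.2). We obtain a graph type $T$ respecting levels, and a map $q\colon T\to T^\circ$ commuting with the point constructors. The components $q_0$ and $q_1$ are identities, so $q$ is an equivalence by (4.14).

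For pushouts, there is consequently a path constructor on $T$ whose image under $\mathsf{ap}_q$ is connected by a path to that of $T^\circ$. Its two projections are then connected by paths to the prescribed path constructors. By (F2) we may replace it by one which projects to them exactly. The axiom of truncatedness or locality lifts as in (4.14).

*Elimination.* Work in the generic context for elimination, with displayed algebra $D$. Define $\mathrm{Elim}(D)$ and $\mathrm{Elim}(D_0)$ as in Section 4.1. The eliminators of $\mathbf M^+$ and $\mathbf Y^+$ give vertices $\varepsilon_i\in\mathrm{Elim}(D_i)$, with constant homotopies in the recursive case.

First, $\varepsilon_0$ lifts to $\mathrm{Elim}(D)$. Note that $\Theta.T$ and $PT$ are balanced. In the non-recursive case, $c_1$ and $c_r$ are monic by projectivity. So (4.11) lifts $e_0$ to a term $e$ with $ec=d$, and then lifts $\beta_0$ if there is one. In the recursive case, lift $e_0$ to any term $e$. The terms $ec$ and $d\circ Pe$ have the same projection to $\mathbf M^+$, so (4.11) connects them by a homotopy over the constant one.

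Next, $\mathrm{Elim}(D)\to\mathrm{Elim}(D_0)\times\mathrm{Elim}(D_1)$ is a Kan fibration. To fill a horn, extend the third component of $e$ by (4.11), and then extend that of $\beta$ or $h$ along a trivial cofibration. Since $\mathrm{Elim}(D_1)$ is contractible by (4.4), we can move our lift to a vertex over $(\varepsilon_0,\varepsilon_1)$. This finishes the non-recursive case.

In the recursive case, pull $(\Theta.T.D)_r$ back along $e_0\times\Phi e_1$. This gives a fibration $S\to(\Theta.T)_r$. Since $e_0$ and $e_1$ are strict morphisms of algebras, $d$ restricts to a $P_r$-algebra structure on $S$, and the fibration is a morphism of algebras. The vertex just found is a section of it which commutes with the structure up to homotopy. By (2.5) there is a section $e_r$ which commutes strictly. The triple $(e_0,e_1,e_r)$ is the required eliminator. ∎

*Proof of Proposition 4.7.* Let $\mathbf G(F)=\mathbf G^+_1$. Under (E), keep only the types that have a level; the lifts constructed in (4.10.2) and (4.14) then have levels too. By (4.12), (4.14) and (4.15), this is a model of $\mathbb T$, the pair of projections is a fibration, and $\pi_0$ is a trivial fibration. The natural weak equivalences (2) give $F\circ L\pi_0\simeq L\pi_1$. ∎

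*Proof of Theorem 4.1.* Let $F\colon\mathcal D\to L\mathbf Z$ be logical. By (4.6) we may assume that $\mathcal D=L\mathbf M$. Put $\mathbf Y=\mathbf Y(L\mathbf Z)$, apply (4.7) to $F$ and to the identity of $L\mathbf Z$, and form
$$\mathbf E=\mathbf G(F)\times_{\mathbf Y}\mathbf G(\mathrm{id}).$$
The composite $\mathbf E\to\mathbf G(\mathrm{id})\to\mathbf Z$ is a fibration by (3.8.1). The map $\mathbf G(\mathrm{id})\to\mathbf Y$ lies in $\mathcal W$, so (3.8.2) gives $L\mathbf E\simeq L\mathbf G(F)\simeq\mathcal D$. Under this equivalence, $L\mathbf E\to L\mathbf Z$ is $F$. The theorem follows from (3.9). ∎

### 4.4. Strict morphisms and the initial model

**Corollary 4.16.** *If $\mathbf M$ is cofibrant, every logical functor $L\mathbf M\to L\mathbf N$ is equivalent to the image of a strict morphism. The initial model presents the initial $\mathbb T$-category.*

*Proof.* The first claim is $(*)$ in the proof of (3.9), for the fibration from $\mathbf N$ to the terminal model. For the second, evaluate (1) at the initial model. ∎

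In particular, take a pseudo morphism out of a freely generated model which induces a logical functor. Up to homotopy it can be replaced by a strict morphism, preserving even the eliminators on the nose.

The second half of (4.16) makes categorical arguments about free structures available for strict type theory. Homotopy canonicity for natural numbers was announced by Kapulkin and Sattler, and a proof is given by Bocquet [2023]. Uemura [2024] uses the Freyd cover to prove canonicity for the initial ∞-category with higher inductive types. That argument now applies to the type theory itself.

**Corollary 4.17.** *Let $\mathbf I$ be the initial model of $\mathsf{HoTT}$, with or without (R). The functor $\mathrm{pt}=\mathrm{Map}(1,-)$ from $L\mathbf I$ to spaces preserves finite limits, finite colimits, truncations and the natural numbers. In particular:*

1. *every closed natural number is propositionally equal to a numeral;*
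2. *if $\|A\|_{-1}$ has a closed term, then so does $A$;*
3. *the closed terms of $\Omega^k\mathbb S^n$, modulo propositional equality, form the classical homotopy group $\pi_k(S^n)$.*

*Proof.* Put $\mathcal C=L\mathbf I$, and choose inaccessibles $\kappa_0<\kappa_1<\cdots$ above its size. Let $\hat{\mathcal C}$ be the ∞-category of pairs $(c,S\to\mathrm{pt}\,c)$, where the space $S$ is $\kappa_n$-small for some $n$. Let its $n$-th class consist of the maps whose first component lies in $\mathcal S_n$ and whose second has $\kappa_n$-small fibres. We check that $\hat{\mathcal C}$ is a $\mathbb T$-category and that the projection to $\mathcal C$ is logical.

Finite limits and monomorphisms are componentwise, so (R) is inherited. Dependent products are given by the usual formula for Artin gluing, as in (4.12). The $n$-th class is classified by the object over $u_n$ whose fibre at $a\colon1\to u_n$ is the space of $\kappa_n$-small families over $\mathrm{pt}(a^*\tilde u_n)$.

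For each inductive former other than W, the algebras in a slice of $\hat{\mathcal C}$ form a comma ∞-category of algebras in spaces and algebras in $\mathcal C$. So initial algebras are componentwise. For W-types, the projection on algebras is a cartesian fibration. Its fibre over the W-type of $\mathcal C$ consists of the algebras of a polynomial functor on a slice of spaces, as in (4.15). This fibre has an initial object, with $\kappa_n$-small fibres when the parameters are in the $n$-th class. An initial object in the fibre over an initial object is initial. This completes the check.

By (4.16), the projection has a logical section. Its second component is a functor $H$ to spaces which preserves all the listed structure, together with a transformation $H\to\mathrm{pt}$. Both functors preserve the terminal object, so the Yoneda lemma makes $\mathrm{pt}$ a retract of $H$. The comparison maps for $\mathrm{pt}$ are then retracts of those for $H$, and hence equivalences. The three statements follow from (3.5.2). ∎
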